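\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Om}{\Omega}
\newcommand{\ol}{\overline}
\newcommand{\bd}{\partial}
\newcommand{\db}{\overline{\partial}}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\sm}{\setminus}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\So}{\mathcal{S}}
\newcommand{\lam}{\mathcal{L}}
\newcommand{\tr}{\mathcal{T}}
\newcommand{\ms}{\mathbf{M}}
\newcommand{\ch}{\mathrm{CH}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
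\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{A characterization of conformal laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a necessary and sufficient condition for a lamination of the circle to be generated by a conformal map, and we determine when this map is unique.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A locally connected continuum which does not separate the plane can be described by saying which of its external rays land together. This is the basis of the models of Julia sets due to Thurston \cite{Thu} and Douady \cite{Dou}. Let $\T$ be the unit circle and let $\Om=\{|z|>1\}\cup\{\infty\}$. Denote by $\Sigma$ the family of univalent maps $f(z)=z+O(1/z)$ of $\Om$, and by $K_f$ the complement of $f(\Om)$. The map $f$ extends continuously to $\ol\Om$ exactly when $K_f$ is locally connected. In that case we write $x\sim_f y$ if $x,y\in\T$ and $f(x)=f(y)$. Denote the convex hull of a set $A$ by $\ch(A)$.

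\begin{dfn}
A \emph{lamination} is a closed equivalence relation $\sim$ on $\T$, with more than one class, such that distinct classes have disjoint convex hulls. A \emph{realization} of $\sim$ is a map $f\in\Sigma$, continuous on $\ol\Om$, for which $\sim_f$ equals $\sim$. A lamination which has a realization is called \emph{conformal}.
\end{dfn}

The relation $\sim_f$ is always a lamination. Conversely, by Moore's theorem \cite{Moo} every lamination is generated by a continuous map of $\ol\Om$ which is one-to-one in $\Om$. This map cannot always be chosen conformal. The obstruction appears already for a family of parallel chords, where one meets the classical welding problem (see Oikawa \cite{Oik} and Bishop \cite{Bis}).

Leung \cite{Leu} asked which laminations are conformal. Using extremal length he obtained some necessary conditions and some sufficient ones. Gupta \cite{Gup} added laminations which identify the ends of the complementary arcs of a Cantor set. Rohde \cite{Roh} and Lin and Rohde \cite{LR} described the laminations of dendrites whose complement is a John domain. The paper \cite{LR} also contains a sufficient condition for a H\"older continuous realization. It is applied there to the Brownian lamination, and by Huang \cite{Hua} to typical quadratic laminations. For arbitrary laminations the question has remained open, and in \cite{Roh} a complete answer is described as seemingly out of reach. The subject of this paper is the general case.

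\smallskip

\noindent\textbf{Main Problem.} \emph{Which laminations are conformal, and when is the realization unique?}

\smallskip

For a real function $u$ on $\T$ put
\[
\|u\|^2=\int_\T u^2\,|dx|+\int_\T\int_\T\frac{|u(x)-u(y)|^2}{|x-y|^2}\,|dx|\,|dy|.
\]

\begin{dfn}\label{SP}
Given a lamination $\sim$, let $\D_\sim$ be the set of all \emph{continuous} functions $u$ on $\T$ which are constant on each class and have $\|u\|<\infty$. We consider two conditions.
\begin{enumerate}
\item[(S)] If $x\not\sim y$, then $u(x)\ne u(y)$ for some $u\in\D_\sim$.
\item[(P)] For every $x\in\T$ we have $\inf\{\|u\|: u\in\D_\sim,\ u(x)=1\}=0$.
\end{enumerate}
\end{dfn}

Thus (S) says that $\D_\sim$ separates classes, and (P) that points have zero capacity with respect to $\D_\sim$. We prove in Theorem~\ref{main} that \emph{a lamination is conformal if and only if it satisfies {\rm (S)} and {\rm (P)}}. By Theorem~\ref{unique}, \emph{the realization is then unique if and only if $\int_\T u\,dv=0$ for all $u,v\in\D_\sim$}. Nothing is assumed about the size of classes or the presence of gaps, and no uniformity in $x$ or in the scale is required. It follows that conformality is a local property and that it survives arbitrary intersections. It also follows that a family of non-crossing chords which is compatible with some conformal lamination is compatible with a finest one.

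Here is the plan of the proof. In Section~\ref{func} we complete $\D_\sim$ to a Hilbert space $V$ and call a univalent map \emph{admissible} if it belongs to $V$ near $\T$. Such a map need not be continuous on $\T$. In Section~\ref{refer} we construct one admissible map whose image serves as a coordinate plane for all of $V$. Section~\ref{plane} contains three lemmas on plane maps.

The main construction is in Section~\ref{tight}. Starting from an admissible map whose oscillation at each class is less than $\e$, it produces one with arbitrarily small oscillation at distance at most $5\e$. In Section~\ref{solution} we iterate this, remove unwanted identifications by a category argument, and solve the Main Problem.

\section{Functions on a lamination}\label{func}

\subsection{Basic properties}
For $r>1$ put $A_r=\{1<|z|<r\}$ and $O_r=\Om\sm A_r$. The \emph{energy} of a function or map $u$ on a set $U$ is $E(u;U)=\int_U|Du|^2\,dA$. It is invariant under conformal changes of the variable. On $\Om$, Lipschitz and Sobolev conditions refer to the spherical metric.

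Recall that $\Sigma$ is compact, and that $K_f\subset\{|w|\le2\}$ and $|f(z)-z|\le3$ for $f\in\Sigma$ \cite{Pom}. A quasiconformal map $G$ of $\C$ is \emph{principal} if it is conformal near $\infty$ and $G(w)=w+O(1/w)$. Any compactly supported dilatation of norm less than $1$ belongs to such a map \cite{AIM}. If the support lies in a disk of radius $\rho$, then $|G-\id|\le3\rho$.

We use two facts of plane topology.
\begin{enumerate}
\item[(T1)] If the hull of each class is collapsed to a point, the Riemann sphere becomes a topological sphere $S$ \cite{Moo}. It contains the compact set $\Om_\sim=\ol\Om/\!\sim$.
\item[(T2)] Let $Y$ be a closed subset of a closed Jordan domain $\Delta$. If $a,b\in Y\cap\bd\Delta$ lie in different components of $Y$, then some path in $\Delta\sm Y$ joins the two components of $\bd\Delta\sm\{a,b\}$.
\end{enumerate}

\begin{lem}\label{nec}
A conformal lamination satisfies {\rm (S)} and {\rm (P)}.
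\end{lem}

\begin{proof}
Let $f$ be a realization and $\theta\in C_c^\infty(\C)$. Then $E(\theta\circ f;\Om)\le E(\theta;\C)$, so $\theta\circ f|_\T\in\D_\sim$ by the trace theorem. This gives (S). For (P), take logarithmic cut-off functions $\theta$ at $f(x)$ with shrinking supports and with energy tending to zero.
\end{proof}

\noindent\textbf{Standing Assumption.} From here until the statement of Theorem~\ref{main}, $\sim$ is a lamination which satisfies (S) and (P).

\smallskip

Let $D$ be the space of real continuous functions on $\ol\Om$ which are constant on classes, locally Lipschitz in $\Om$, and of finite energy. It contains the harmonic extensions of the functions of $\D_\sim$. Let $V$ be the closure of $D$ in $W^{1,2}(\Om)$. Clearly $V$ contains all elements of $W^{1,2}(\Om)$ which vanish near $\T$. A function or map \emph{belongs to $V$ (or $D$) near $\T$} if its coordinates agree on some $A_r$ with elements of that space.

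\begin{lem}\label{basic}
The following claims hold.
\begin{enumerate}
\item If $\theta:\mathbb R^m\to\mathbb R$ is Lipschitz and $u_1,\dots,u_m$ lie in $D$ (or in $V$), then so does $\theta(u_1,\dots,u_m)$.
\item Suppose that finitely many open sets cover $\ol\Om$ and that each class lies in one of them. Then there is a subordinate partition of unity in $D$.
\item For a class $C$ and $r>1$ there are functions $\chi\in D$ of arbitrarily small energy with $\chi=1$ near $C$ and $\chi=0$ on $O_r$.
\end{enumerate}
\end{lem}

\begin{proof}
Claim (1) is clear for $D$, and follows for $V$ since $V$ is weakly closed. By (S) the algebra $D$ separates points of $\Om_\sim$, so it is uniformly dense in $C(\Om_\sim)$. Approximating a continuous partition of unity, truncating and normalizing, we get (2). For (3) take $x\in C$ and $u$ as in (P). Extend $u$ harmonically and multiply $\min(1,2|u|)$ by a fixed radial cut-off function.
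\end{proof}

We write $u_j\Rightarrow u$ if the functions $u_j$ are uniformly bounded near $\T$ and there are $r_j\to1$ such that $u_j=u$ outside $A_{r_j}$ and $E(u_j;A_{r_j})\to0$. For $u$ of finite energy near $\T$, the numbers $r_j$ may be replaced by any larger ones tending to $1$. Hence this kind of convergence is preserved by Lipschitz functions of several variables.

\begin{lem}\label{exh}
Let $\F\subset W^{1,2}(\Om)$ be a space of bounded functions. Suppose that it is closed under Lipschitz functions of several variables and contains all Lipschitz functions vanishing near $\T$. If a bounded locally Lipschitz function $u$ lies in the closure of $\F$, then $u_j\Rightarrow u$ for some $u_j\in\F$.
\end{lem}

\begin{proof}
Let $v_n\in\F$ converge to $u$. After truncation they are uniformly bounded. Take a radial cut-off function $\kappa_j$ equal to $1$ on $O_{1+1/j}$ and to $0$ near $\T$. Put $u_j=\kappa_ju+(1-\kappa_j)v_n$ with $n=n(j)$ large.
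\end{proof}

\begin{dfn}
A map $f\in\Sigma$ is \emph{admissible} if it belongs to $V$ near $\T$. Equivalently, $\theta\circ f\in V$ for all $\theta\in C_c^\infty(\C)$.
\end{dfn}

Since $E(\theta\circ f;\Om)\le E(\theta;\C)$ and $V$ is weakly closed, a locally uniform limit of admissible maps is admissible.

\subsection{Conjugate functions}
We need one-dimensional metric currents $T(a,\psi)$ in the sense of \cite{AK}. Mass is denoted by $\ms$. A current $T$ is \emph{acyclic} if $\bd T'=0$ and $\ms(T')+\ms(T-T')=\ms(T)$ imply $T'=0$. The next result of Paolini and Stepanov extends a theorem of S.~Smirnov.

\begin{thm}[{\cite[Theorem 5.1]{PS}}]\label{ps}
Let $T$ be an acyclic normal one-dimensional current in a compact metric space. Then there is a finite measure $m$ on injective Lipschitz curves with endpoints in the support of $\bd T$ such that $T=\int[\![\gamma]\!]\,dm(\gamma)$ and $\ms(T)=\int\mathrm{length}(\gamma)\,dm(\gamma)$.
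\end{thm}

Condition (P) enters the proof only through the following lemma.

\begin{lem}\label{conj}
Let $q$ be smooth with compact support in $\{r<|z|<\infty\}$, where $r>1$. Suppose that $u\in V$ satisfies
\begin{equation}\label{neu}
\int_\Om\nabla u\cdot\nabla\ph\,dA=\int_\Om q\ph\,dA\qquad\text{for all }\ph\in V.
\end{equation}
Then $u$ is harmonic in $A_r$ and has a single-valued conjugate $v$ there. The function $v$ extends continuously to $\T$ and is constant on classes.
\end{lem}

\begin{proof}
By \eqref{neu} the function $u$ is harmonic in $A_r$ with zero flux through the circles $|z|=\rho$, so $v$ exists. Fix a class $C$ and a function $\chi$ as in Lemma~\ref{basic}(3). It is enough to find a neighborhood of $C$ on which the oscillation of $v$ is at most $\|\nabla\chi\|_2\|\nabla u\|_2$.

Choose a sequence $\ph_1=\chi,\ph_2,\dots$ in $D$ which is dense in $V$ and separates points of $\Om_\sim$. We require that near each finite point of $\Om$ two of its members coincide with $\re z$ and $\im z$. If $a_k>0$ decrease fast enough, then
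\[
d(p,p')=\sum a_k|\ph_k(p)-\ph_k(p')|
\]
is a metric inducing the topology of $\Om_\sim$. We may assume that $\sum a_k\|\nabla\ph_k\|_2<\infty$ and that $\sum a_k\Lip(\ph_k)$ converges on each compact subset of $\Om$. Then every $d$-Lipschitz function $\psi$ belongs to $D$, and
\[
|\nabla\psi\cdot\nabla u|\le\Lip(\psi)\sum a_k|\nabla\ph_k\cdot\nabla u|\quad\text{a.e.}
\]
Hence $T(a,\psi)=\int_\Om a\,\nabla\psi\cdot\nabla u\,dA$ is a current in $(\Om_\sim,d)$. By \eqref{neu} it is normal with $\bd T=q\,dA$.

For any current $T'$ let $T'_k$ be the measure $T'(\cdot,\ph_k)$ and $\|T'_k\|$ its total variation. All finite sums $\sum\pm a_k\ph_k$ are $1$-Lipschitz, so $\ms(T')\ge\sum a_k\|T'_k\|$. For $T'=T$ the last display shows that equality holds.

Let us check that $T$ is acyclic. Suppose that $\bd T'=0$ and $\ms(T')+\ms(T-T')=\ms(T)$. Then $\|T'_k\|+\|T_k-T'_k\|=\|T_k\|$ for all $k$, and $\ms(T')=\sum a_k\|T'_k\|$. Thus $T'_k$ has a density with respect to $T_k$, with values in $[0,1]$. Apply this to the local coordinates. By the locality, chain rule and continuity properties of currents \cite[Theorem 3.5]{AK}, we get $T'_k=(b\cdot\nabla\ph_k)\,dA$ for all $k$. Here each coordinate of the vector field $b$ lies between $0$ and the corresponding coordinate of $\nabla u$. In particular $b\in L^2$ and $|b|^2\le b\cdot\nabla u$. Now $\bd T'=0$ gives $\int b\cdot\nabla\ph_k\,dA=0$ for all $k$, and hence $\int b\cdot\nabla u\,dA=0$. So $b=0$ and $T'=0$.

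Take $m$ from Theorem~\ref{ps}. For each $k$ we have $\|T_k\|\le\int\Var(\ph_k\circ\gamma)\,dm$. Summing with the weights $a_k$ gives an equality, so equality holds for every $k$. In particular,
\begin{equation}\label{var}
\int\Var(\chi\circ\gamma)\,dm(\gamma)\le\|\nabla\chi\|_2\|\nabla u\|_2.
\end{equation}

Let $N$ be a connected open neighborhood of the point $C$ in the sphere $S$ such that $\chi=1$ on $N\cap\Om_\sim$. Let $\mu,\mu'$ be smooth probability measures with compact supports in $N\cap\Om$. Choose a smooth $1$-form $\alpha$ with compact support in $A_r$ and $d\alpha=\mu-\mu'$. Then
\[
\int v\,d\mu-\int v\,d\mu'=\int\alpha\wedge dv=T(\alpha)=\int\Big(\int_\gamma\alpha\Big)dm(\gamma).
\]
Almost every $\gamma$ is an arc with both ends in $O_r$. Each component of $\gamma\sm O_r$, completed by an arc of $\bd O_r$, is a Jordan curve in $S$. Up to sign, the integral of $\alpha$ over it is the $(\mu-\mu')$-measure of one of its sides. This integral has modulus at most $1$, and vanishes unless the component meets $N$. A component which meets $N$ contributes at least $1$ to the variation of $\chi$. Hence $|\int_\gamma\alpha|\le\Var(\chi\circ\gamma)$. By \eqref{var} the oscillation of $v$ on $N\cap\Om$ is at most $\|\nabla\chi\|_2\|\nabla u\|_2$.
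\end{proof}

\section{The reference map}\label{refer}

We adapt to the space $V$ the classical construction of parallel slit maps and of their average \cite{Sch,AB}. Let $R(z)=cz+a/(z-\zeta)$, where $a,c\in\C$ and $1<|\zeta|<\infty$. Take a smooth function $\kappa$ equal to $1$ near $\zeta$ and $\infty$ and to $0$ near $\T$. Let $q$ be the Laplacian of $\kappa\re R$, computed away from the poles. It is smooth, compactly supported and has integral zero. Hence \eqref{neu} has a solution $u_R\in V$, unique up to a constant.

The function $\kappa\re R+u_R$ is harmonic away from the poles. For a suitable choice of the constant it is the real part of a meromorphic function $P_R$ such that $P_R-R$ is holomorphic in $\Om$ and vanishes at $\infty$. The function $P_R$ does not depend on $\kappa$ and is real-linear in $R$. By Lemma~\ref{conj} it belongs to $V$ near $\T$.

\begin{lem}\label{val}
Let $R$ have degree $d\in\{1,2\}$. Then $P_R$ takes each value at most $d$ times, and almost every value exactly $d$ times.
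\end{lem}

\begin{proof}
Let $n(w)$ be the number of solutions of $P_R=w$, counted with multiplicity. Since $P_R$ has finite energy near $\T$ and has $d$ poles, $n-d$ is integrable over $\C$. For $\theta\in C_c^\infty(\C)$ the function $\ph=\theta\circ P_R$ lies in $V$ and vanishes near the poles. By \eqref{neu} and a change of variables,
\[
0=\int_\Om\nabla\ph\cdot\nabla\re P_R\,dA=\int_\C\theta_x\,n\,dA.
\]
So $n$ is essentially constant on almost every horizontal line, and $n=d$ a.e. The set $\{n>d\}$ is open, hence empty.
\end{proof}

By real linearity we can write
\[
P_{cz}=cf_0+\bar c\,g_0,\qquad P_{a/(z-\zeta)}=af_\zeta+\bar a\,g_\zeta,
\]
where $f_0=z+O(1/z)$ and $g_0=O(1/z)$. Let $\F_0$ be the set of functions $\theta\circ f_0$ with $\theta$ Lipschitz on the Riemann sphere.

\begin{thm}\label{ref}
The map $f_0$ is univalent and admissible, and $\F_0$ is dense in $V$.
\end{thm}

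\begin{proof}
For distinct finite points $z,z'\in\Om$ write $[f]=f(z)-f(z')$. By Lemma~\ref{val}, $c[f_0]+\bar c[g_0]\ne0$ whenever $|c|=1$. This means that $|[f_0]|\ne|[g_0]|$. The set of pairs $(z,z')$ is connected, so the behavior at $\infty$ shows that always $|[g_0]|<|[f_0]|$. Thus $f_0\in\Sigma$. It is admissible, and $\F_0\subset V$.

Fix $\zeta$, a number $1<r<|\zeta|$, and a closed disk $B\subset\{|z|>r\}$ centered at $\zeta$. By Lemma~\ref{val} the functions $f_\zeta,g_\zeta$ are bounded on $A_r$. The distance between $P_{cz}(B)$ and $P_{cz}(A_r)$ is bounded below for $|c|=1$. Hence there is $a_0>0$ with the following property. If $|c|=1$, $|a|\le a_0$ and $w\in P_R(A_r)$, then $P_R-w$ has winding number zero on $\bd B$. For $a\ne0$ it has a pole in $B$, and therefore also a zero. By Lemma~\ref{val}, $P_R$ is then one-to-one on $A_r$.

Put $a=cb$ and let $c$ vary. For distinct $z,z'\in A_r$ and $|b|\le a_0$ we get
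\[
\big|[f_0]+b[f_\zeta]\big|\ne\big|[g_0]+\bar b[g_\zeta]\big|.
\]
By continuity in $b$ the left side is the larger one, so it never vanishes. It follows that $a_0|[f_\zeta]|\le|[f_0]|$ and $a_0|[g_\zeta]|\le3|[f_0]|$. So $f_\zeta$ and $g_\zeta$ are Lipschitz functions of $f_0$ on $A_r$. Therefore $u_R\in\F_0$ for $R=a/(z-\zeta)$.

Finally, let $h\in V$ be orthogonal to $\F_0$ in the Dirichlet product. Then $h$ is harmonic in $\Om$. For the same $R$, equation \eqref{neu} and Green's formula give
\[
0=\int qh\,dA=4\pi\re\big(a\,h_z(\zeta)\big).
\]
As $a$ and $\zeta$ are arbitrary, $h$ is constant.
\end{proof}

We write $K_0=K_{f_0}$. For $\rho>1$ we denote by $\Delta_\rho\supset K_0$ the closed Jordan domain bounded by $f_0(\bd O_\rho)$.

\begin{cor}\label{qc}
If $G$ is a principal quasiconformal map which is conformal off $K_0$, then $G\circ f_0$ is admissible.
\end{cor}

\begin{proof}
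For $\theta\in C_c^\infty(\C)$ the function $\theta\circ G$ is a limit of smooth functions, both uniformly and in energy. Hence $\theta\circ G\circ f_0\in V$.
\end{proof}

\section{Three lemmas on plane maps}\label{plane}

The first lemma pulls thin fingers out of an open set at a negligible cost. A similar device underlies the flexible curves of \cite{Bis}.

\begin{lem}\label{finger}
Let $K\subset\C$ be compact, $U=\C\sm K$, and let $W\supset K$ be open. Let $\Y$ be a family of disjoint connected open sets, each meeting $U$, and let $Z\subset\bigcup\Y$ be finite. Then there are $C^1$ diffeomorphisms $\Theta$ of $\C$, compactly supported in $W\cap\bigcup\Y$ and preserving each $Y\in\Y$, such that $Z\subset\Theta(U)$ and $E(\Theta-\id;U)$ is arbitrarily small.
\end{lem}

\begin{proof}
The hypotheses are inherited by $\Theta(U)$. Also, $E(\Theta'\circ\Theta-\Theta;U)$ is at most $E(\Theta'-\id;\Theta(U))$ times a constant depending on $\Theta$. So we may compose finitely many moves. We join a point of $Z\cap Y$ to $U\cap Y$ by a fine chain in $Y$ and capture the points of the chain one at a time. Thus it is enough to capture a point $z\in K\cap Y$ such that the closed disk of radius $2\rho$ about $z$ lies in $Y$, where $\rho=\dist(z,U)$. Our move will be supported arbitrarily close to $K$, so points captured earlier are not lost.

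If $\rho=0$, use a $C^1$-small diffeomorphism supported near $z$. Otherwise choose coordinates in which $z=(\rho,0)$ and $0\in\bd U$. Take a smooth function $a$ with $a=\rho$ on $(-\infty,0]$, $a=0$ on $[3\rho/2,\infty)$ and $-1<a'\le0$. For small $\ell>0$ take a smooth non-increasing function $\chi$ with $\chi=1$ near $0$, $\chi=0$ on $[\ell,\infty)$ and $\int_0^\ell\chi'(y)^2y\,dy<\ell$. Put
\[
\Theta(x,y)=\Big(x+a(x)\,\chi\big(\sqrt{\min(x,0)^2+y^2}\,\big),\ y\Big).
\]
The first coordinate has positive $x$-derivative, so $\Theta$ is a diffeomorphism. It is supported near the segment $[0,3\rho/2]\subset K$. The part of its support in $U$ lies in the union of the half-disk $\{x\le0,\ x^2+y^2\le\ell^2\}$ and the cusps $\{0\le x\le2y^2/\rho,\ |y|\le\ell\}$. Hence $E(\Theta-\id;U)=O(\ell)$. Now $z=\Theta(0)\in\bd\Theta(U)$, and we are in the case $\rho=0$.
\end{proof}

Next we remove folds from a map onto a square. As in \cite{IKO} we use harmonic replacement. Our boundary values need not be monotone, and energy is counted only on a given set, so we rely on the following theorem of Alessandrini and Nesi. (The period cell in \cite{AN} is a square. Matrix coefficients are allowed there, so a linear change of variables gives the form stated here.)

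\begin{thm}[\cite{AN}]\label{an}
Let $\sigma$ be a measurable function on $\mathbb R^2$, periodic with respect to a lattice and bounded between positive constants. Let $L$ be an invertible linear map. If $M\in W^{1,2}_{loc}(\mathbb R^2;\mathbb R^2)$ satisfies $\operatorname{div}(\sigma\nabla M)=0$ and $M-L$ is periodic, then $M$ is a homeomorphism of $\mathbb R^2$.
\end{thm}

\begin{lem}\label{square}
Let $Q$ be a closed square, $h:Q\to\C$ an orientation preserving embedding, and $R=h(Q)$. Let $\ph:R\to Q$ be Lipschitz with $\ph(h(I))\subset I$ for each side $I$ of $Q$. Let $U\subset R$ be open in $\C$ and let $t>0$. Then there is a continuous map $\Phi:R\to Q$, of class $W^{1,2}$ in the interior and with non-negative Jacobian a.e., such that $\Phi=\ph$ on $\bd R$ and
\[
E(\Phi;U)\le c_0E(\ph;U)+t.
\]
Here $c_0$ is an absolute constant.
\end{lem}

\begin{proof}
We may take $Q=[0,1]^2$. After a conformal change of variables $R$ is a rectangle $[0,a]\times[0,1]$ whose sides correspond to those of $Q$. The map $\ph$ remains continuous and of finite energy. Let $\sigma=1$ on $U$, and let $\sigma$ be a small positive constant on $R\sm U$. Extend $\sigma$ to the plane by reflections in the sides of $R$.

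Let $M$ minimize $\int\sigma|DM|^2$ over a period cell, among maps for which $M(x,y)-(x/a,y)$ has the periods $(2a,0)$ and $(0,2)$. The minimizer is unique up to translation. Hence it can be chosen to intertwine the reflections in the sides of $R$ with those in the sides of $Q$. By Theorem~\ref{an} it maps $R$ homeomorphically onto $Q$, side to side, so its Jacobian is non-negative a.e. The extension of $\ph$ by reflections is a competitor. Therefore $E(M;U)$ exceeds $E(\ph;U)$ by as little as we wish.

It remains to restore the boundary values. Let $\kappa,\beta$ be linear on each third of $[0,1]$, with values $0,0,1,1$ and $1,0,0,1$ respectively at the points $0,\frac13,\frac23,1$. Write $\ph=(u,v)$ and $M=(p,q)$, and put
\[
\Phi_1=\kappa(p)+\beta(q)\big(u-\kappa(p)\big),\qquad
\Phi_2=\kappa(q)+\beta(p)\big(v-\kappa(q)\big).
\]
Then $(\Phi_1,\Phi_2)=\ph$ on $\bd R$. On the set $\{p,q\le\frac13\}$ replace this pair by $\big((\Phi_1-\Phi_2)_+,(\Phi_2-\Phi_1)_+\big)$. Nothing changes where $p$ or $q$ equals $0$ or $\frac13$, because one of $\Phi_1,\Phi_2$ vanishes there. Treat the other three corners symmetrically.

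The resulting map $\Phi$ is a Lipschitz function of $(\ph,M)$ with an absolute constant, which gives the energy bound. It equals $(\kappa(p),\kappa(q))$ where $p,q\in[\frac13,\frac23]$. Elsewhere it takes values in $\bd Q$. So its Jacobian is non-negative a.e.
\end{proof}

The last lemma corrects a nearly conformal map of the reference plane.

\begin{lem}\label{straight}
For every $\eta\in(0,1)$ there is $t>0$ with the following property. Let $\Phi\in W^{1,2}_{loc}(\C;\C)$ be continuous, holomorphic for $|w|>12$, and equal to $w+O(1/w)$ at $\infty$. Suppose that
\begin{enumerate}
\item the Jacobian of $\Phi$ is non-negative a.e. on $K_0$;
\item $\int_{\C\sm K_0}|\db\Phi|^2\,dA<t$;
\item $|\Phi\circ h-\id|<t$ for some homeomorphism $h$ of $\C$.
\end{enumerate}
Then $|G-\Phi|<\eta$ for a principal quasiconformal map $G$ which is conformal off $K_0$.
\end{lem}

\begin{proof}
On $K_0$ we have $\db\Phi=\nu\,\bd\Phi$ with $|\nu|\le1$. Let $G$ have dilatation $\mu=\lambda\nu$ on $K_0$ and $0$ elsewhere, where $0<\lambda<1$. Put $k=\Phi\circ G^{-1}-\id$. Then
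\[
\int_\C|\db k|^2dA=\int_\C\frac{|\db\Phi-\mu\,\bd\Phi|^2}{1-|\mu|^2}\,dA
\le t+(1-\lambda)\int_{K_0}|\bd\Phi|^2dA,
\]
which is less than $2t$ for $\lambda$ close to $1$. The function $k$ is the Cauchy transform of $\db k$, which is supported in a fixed disk. Hence $\|Dk\|_2$ and the $L^2$-norm of $k$ on any unit disk are $O(\sqrt t)$. So if $t$ is small, every point $w$ is the center of a circle of radius at most $\eta/4$ on which $|k|<\eta/2$.

Suppose that $|k(w)|\ge\eta$, where $w=G(h(p))$. Consider the ray from $p$ in the direction of $k(w)$. Its image under $G\circ h$ meets our circle at a point $w'=G(h(p'))$. By (3), the vector $k(w')-k(w)$ differs from $p'-p$ by at most $2t+\eta/4$. Hence $|k(w')|\ge\eta-2t-\eta/4\ge\eta/2$ for $t\le\eta/8$, a contradiction.
\end{proof}

\section{Tight maps}\label{tight}

The \emph{cluster set} of $f\in\Sigma$ at a class $B$ is the set of limits of sequences $f(z_n)$ with $z_n\in\Om$ tending to points of $B$.

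\begin{dfn}
A map $f\in\Sigma$ is \emph{$\e$-tight} if the following holds. For each class $B$ the cluster set of $f$ at $B$ lies in a continuum $X_B\subset K_f$ of diameter less than $\e$, and $f(\Om)$ meets every open square of side $\e/2$.
\end{dfn}

Every map in $\Sigma$ is $10$-tight. To improve tightness we draw a fine grid whose \emph{vertices} lie in the image of the map. Near $K_f$ the grid lines then do not cross each other. This allows us to transfer them one at a time to the reference plane, where Lemmas~\ref{square} and~\ref{straight} apply.

\begin{prop}\label{step}
Let $f$ be admissible and $\e$-tight, with continua $X_B$. Let $\Y$ be a family of disjoint connected open sets of diameter less than $\e$, each meeting $f(\Om)$, whose union is dense in $\C$. Let $C_1\ne C_2$ be classes and let $\delta>0$. Then there is an admissible $\delta$-tight map $g$, with continua $X'_B$, such that
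\begin{enumerate}
\item[(a)] $|g-f|<5\e$ on $\Om$, and $|g-f|<\delta$ on $O_{1+\delta}$;
\item[(b)] if $i\in\{1,2\}$ and $X_{C_i}\subset Y\in\Y$, then the cluster set of $g$ at $C_i$ lies within $\delta$ of $Y$;
\item[(c)] $X'_{C_1}\cap X'_{C_2}=\emptyset$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\eta=\min(1,\e,\delta)/200$ and take $t$ from Lemma~\ref{straight}. An area or an integral will be called \emph{small} if it is less than $t$ times a sufficiently small absolute constant. A \emph{sector} about a class $B$ is a set
\[
\{z:\ 1\le|z|<1+\rho,\ \dist(z/|z|,B)<\rho\}.
\]
We call $1+\rho$ its \emph{height}. A sector has finitely many components, and each of them meets $B$.

\smallskip

\textbf{Step 1. The grid.} Choose $0<s<\min(\eta,t/2)$ so that the $3s$-neighborhood of $K_f$ misses $f(O_{1+\delta})$ and meets $f(\Om)$ in a set of small area. Let $W$ be the $s$-neighborhood of $K_f$. Take a square grid of mesh $s$ with all vertices in $\bigcup\Y$. Apply Lemma~\ref{finger} to $K_f$ and the vertices lying in $W$, and put $e=\Theta\circ f$.

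Then $|\Theta-\id|<\e$ and $e(\Om)$ contains all vertices. We may assume that $\int_\Om|\db e|^2$ is small. We may also assume that $E(e;e^{-1}(W^*))$ is small, where $W^*$ is the union of the closed grid squares which meet $W$.

Choose finitely many sectors $N_i$ about classes $B_i$ so that every class lies in some $N_i$ and $e(N_i\cap\Om)$ lies within $s$ of $\Theta(X_{B_i})$. We arrange that $B_1=C_1$, $B_2=C_2$, and that for $k=1,2$ the class $C_k$ misses $\ol{N_i}$ unless $i=k$.

Take $1<r<1+\delta$, less than the heights of all $N_i$, and let $J$ be the closed Jordan domain bounded by $e(\bd O_r)$. If $r$ is close to $1$, then $J$ lies in $W$ and contains no vertex. By Sard's theorem we may assume that $\bd J$ is transversal to the grid. The grid then meets $J$ in finitely many \emph{disjoint} segments, which we call \emph{cuts}. They divide $J$ into closed \emph{pieces}.

The pieces have piecewise $C^1$ boundaries without cusps. So there is a bi-Lipschitz map of $J$ onto a round disk which takes the cuts to straight chords. Convex sets and convex combinations in $J$ will refer to this coordinate. Every closed convex subset of $J$ is a Lipschitz retract of $\C$, and every connected union of pieces is convex.

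Let $H_i$ be the union of the pieces which meet the connected set
\[
\Theta(X_{B_i})\cup e\big(N_i\cap\{1<|z|\le r\}\big).
\]
It is convex and lies within $3s$ of $\Theta(X_{B_i})$. In particular $\diam H_i\le3\e+6s$.

\smallskip

\textbf{Step 2. A continuous approximation.} The map $e$ belongs to $V$ near $\T$. By Lemma~\ref{exh} there are maps $e_n\Rightarrow e$ which are locally Lipschitz and belong to $D$ near $\T$. By Lemma~\ref{basic}(2) there are non-negative $\chi_i\in D$, supported in $N_i$, with sum $1$ on $\ol{A_r}$. Let $p_i:\C\to H_i$ be Lipschitz retractions. Define $F$ on $\ol{A_r}$ as the convex combination $\sum\chi_i\,p_i(e_n)$, and put $F=e$ on $O_r$.

These maps also converge to $e$ in the sense of $\Rightarrow$. Fix $n$ so large that $F=e$ near $\bd O_r$ and $E(F;e^{-1}(W^*))$ is small. The map $F$ belongs to $D$ near $\T$.

\smallskip

\textbf{Step 3. Passing to the reference plane.} By Theorem~\ref{ref} and Lemma~\ref{exh} there are locally Lipschitz maps $\ph_j:\C\to\C$ with $\ph_j\circ f_0\Rightarrow F$. Using a retraction we get $\ph_j(\Delta_r)\subset J$. We now modify $\ph_j$ so that equivalent points become joined by continua with small images.

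Choose finitely many sectors $M_k$, of height less than $r$, about distinct classes $C_k$, the first two of which are the given ones. We require that every class lie in some $M_k$, and that $F(\ol{M_k})$ lie in a closed convex set $L_k\subset J$ of diameter less than $s$. Take functions $\xi_k\in D$ with values in $[0,1]$, supported in pairwise disjoint sectors about $C_k$ contained in $M_k$. We take $\xi_k=1$ on the closure of a still smaller sector $M'_k$ about $C_k$. Let $\Gamma_k\subset C_k$ be a finite set which meets every component of $M'_k$.

Let $\tr$ be the following finite tree with edges of length $1$. It has a vertex $v_k$ for each $k$, and a vertex for each component of the closed unit disk with all the sets $\ch(\Gamma_k)$ removed. A component is joined to $v_k$ if its closure meets $\ch(\Gamma_k)$. The components of $\tr\sm\{v_k\}$ correspond bijectively to those of $\T\sm\Gamma_k$.

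Let $r'>1$ be less than the heights of all $M'_k$. Define $\tau:\ol{A_{r'}}\to\tr$ as follows. If $\xi_k(z)=1$, put $\tau(z)=v_k$. If there is no such $k$, then $z/|z|$ lies in one of the above components, say with vertex $v$. Put $\tau(z)=v$ if all $\xi_k(z)$ vanish. If $0<\xi_k(z)<1$, then $v$ is adjacent to $v_k$, and we let $\tau(z)$ be the point of the edge $[v,v_k]$ at distance $\xi_k(z)$ from $v$.

Realize $\tr$ as a polygonal tree in the plane. Since hulls of classes are disjoint, $\tau$ is constant on classes, and it belongs to $D$ near $\T$. The tree is a Lipschitz retract of the plane. So, as before, there are Lipschitz maps $\tau_j:\Delta_{r'}\to\tr$ with $\tau_j\circ f_0\Rightarrow\tau$. Choose $r_j\to1$ so that $\ph_j\circ f_0=F$ and $\tau_j\circ f_0=\tau$ outside $A_{r_j}$. From now on $j$ is large.

Let $\beta$ be a Lipschitz cut-off function equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. Put $\beta_{kj}=\beta(\dist(\tau_j,v_k))$, and let $\pi_k:\C\to L_k$ be Lipschitz retractions. On $\Delta_{r'}$ replace $\ph_j$ by the convex combination
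\[
\Big(1-\sum_k\beta_{kj}\Big)\ph_j+\sum_k\beta_{kj}\,\pi_k(\ph_j).
\]
Nothing changes outside $\Delta_{r_j}$, and still $\ph_j\circ f_0\Rightarrow F$. Moreover,
\begin{equation}\label{anchor}
\ph_j(w)\in L_k\quad\text{whenever}\quad\dist(\tau_j(w),v_k)\le\tfrac14.
\end{equation}

All points of $f_0(r_j\Gamma_k)$ lie in one component $Z_{kj}$ of $\Delta_{r_j}\cap\tau_j^{-1}(v_k)$. Indeed, otherwise (T2) gives a path whose $\tau_j$-image avoids $v_k$ and joins two different components of $\tr\sm\{v_k\}$.

\smallskip

\textbf{Step 4. Removing folds.} Take $0<s'<s/4$ so that the $s'$-neighborhoods of the cuts are disjoint. In each coordinate, collapse the $s'$-neighborhood of every grid value to this value, by a monotone $2$-Lipschitz map equal to the identity outside the $2s'$-neighborhoods. Interpolate linearly between the resulting plane map on $\{|w|\le5\}$ and the identity on $\{|w|\ge6\}$. We get a map $\Lambda$ which sends each grid square into itself and has an absolute Lipschitz constant. It differs from the identity on a set whose area tends to zero with $s'$. So we may assume that $\int_\Om|\db(\Lambda\circ e)|^2$ is small.

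On $\bd\Delta_r$ the map $\ph_j$ is the homeomorphism $e\circ f_0^{-1}$ onto $\bd J$. A cut $I$ separates $J$. By (T2), the two points of $\bd\Delta_r$ which correspond to the ends of $I$ are joined by a continuum in $\Delta_r\cap\ph_j^{-1}(I)$. Hence they are joined by a piecewise smooth crosscut of $\Delta_r$ whose $\ph_j$-image lies within $s'$ of $I$. These crosscuts are pairwise disjoint. By the Schoenflies theorem there is a homeomorphism $h_j$ of $\C$ which equals $f_0\circ e^{-1}$ outside $J$ and takes each cut to its crosscut.

Let $Q$ be a grid square. If $Q$ misses $J$, put $\Phi_j=\Lambda\circ\ph_j$ on $h_j(Q)$. If $Q$ meets $J$, then $\Lambda\circ\ph_j\circ h_j$ maps each side of $Q$ into itself. In this case compose $\Lambda\circ\ph_j$ with the nearest point projection onto $Q$. Apply Lemma~\ref{square}, with $U$ the interior of $h_j(Q)\sm K_0$, and call the result $\Phi_j$.

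We obtain a continuous map $\Phi_j\in W^{1,2}_{loc}$ with $\Phi_j(h_j(Q))\subset Q$ for all $Q$. Its Jacobian is non-negative a.e. on $K_0$, and it equals $f\circ f_0^{-1}$ for $|w|>12$. Take the additive errors in Lemma~\ref{square} tending to zero with $j$. Then, with an absolute constant $c_1$,
\[
\limsup_{j\to\infty}\int_{\C\sm K_0}|\db\Phi_j|^2\le\int_\Om|\db(\Lambda\circ e)|^2+c_1E\big(F;e^{-1}(W^*)\big)<t.
\]
Lemma~\ref{straight} gives principal maps $G_j$, conformal off $K_0$, with $|G_j-\Phi_j|<\eta$.

Let a connected set $Z$ meet $h_j(Q)$. If it meets $h_j(\bd Q)$, then $\ph_j(Z)$ comes within $s'$ of $Q$. Otherwise $Z\subset h_j(Q)$. In that case $\ph_j(Z)$ meets $Q$ provided $Z$ is not contained in the interior of $\Delta_r$. This proves two estimates.
\begin{enumerate}
\item[(i)] For any connected $Z$ we have $\diam G_j(Z)\le\diam\ph_j(Z)+6\eta$.
\item[(ii)] If, in addition, $Z$ is not contained in the interior of $\Delta_r$, then $G_j(Z)$ lies within $3\eta$ of $\ph_j(Z)$.
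\end{enumerate}

\smallskip

\textbf{Step 5. Separating $C_1$ from $C_2$.} Fix a Lipschitz cut-off function $\kappa$ equal to $1$ near $K_0$ and supported in the interior of $\Delta_{r'}$. Consider the function $\kappa\cdot(1-4\dist(\tau_j,v_1))_+$. Let $U_j$ be the component of the set where it is positive which contains $Z_{1j}$. Let $\psi_j$ equal this function on $U_j$ and vanish elsewhere. Then $\psi_j$ is Lipschitz, and $E(\psi_j;\C\sm K_0)$ is bounded in $j$. By \eqref{anchor} and (i), $\diam G_j(U_j)\le7\eta$.

Take a principal map with dilatation supported in $G_j(U_j\cap K_0)$ which stretches by a large factor in the direction of the gradient of $\psi_j\circ G_j^{-1}$. It divides the energy of this function on $G_j(K_0)$ by that factor, and it moves points by at most $21\eta$. Let $G'_j$ be $G_j$ followed by this map. If the factors are large enough, then
\begin{equation}\label{bounded}
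\sup_jE\big(\psi_j\circ(G'_j)^{-1};\C\big)<\infty.
\end{equation}
Estimates (i) and (ii) hold for $G'_j$ with $50\eta$ and $25\eta$ in place of $6\eta$ and $3\eta$.

\smallskip

\textbf{Step 6. The limit.} By Corollary~\ref{qc} the maps $g_j=G'_j\circ f_0$ are admissible. Pass to a subsequence which converges locally uniformly to an admissible map $g$.

For $z\in O_r$, estimate (ii) gives $|g(z)-e(z)|\le25\eta$. This proves (a) on $O_r$. Since $e(O_r)$ contains all vertices of the grid, it also shows that $g(\Om)$ meets every open square of side $\delta/2$.

For $z\in A_r$ let $I$ be the radial segment from $z$ to $\bd O_r$. Every $N_i$ which meets $I$ contains $I$, and then $e(z)\in H_i$. The union of these $H_i$ is convex, so it contains $F(I)$. By (ii) with $Z=f_0(I)$, the point $g(z)$ lies within $25\eta$ of this union. Hence $|g(z)-e(z)|\le3\e+31\eta$, which completes the proof of (a). If $z$ is close to $C_k$, where $k=1,2$, then the union is just $H_k$. This proves (b).

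It remains to find the continua $X'_B$. For $r_j<\rho<r'$ the set
\[
Z_{kj}(\rho)=Z_{kj}\cup f_0\big(\ol{M_k}\cap\{r_j\le|z|\le\rho\}\big)
\]
is a continuum whose $\ph_j$-image lies in $L_k$. By (i) its $G'_j$-image has diameter at most $51\eta$. Pass to a subsequence along which these images converge in the Hausdorff metric, for every $k$ and for each term of a sequence $\rho\downarrow1$. For fixed $k$ the limits are nested continua. Their intersection is a continuum of diameter less than $\delta$ which contains the cluster set of $g$ at every class $B\subset M_k$. It lies in $K_g$ by Hurwitz's theorem, because $G'_j(Z_{kj}(\rho))$ misses $g_j(\{|z|>\rho\})$. We take it for $X'_B$.

For the classes $C_1$ and $C_2$ we use $M'_1$ and $M'_2$ in place of $M_1$ and $M_2$. Fix $\rho$ close to $1$. Then $\psi_j=1$ on $Z_{1j}(\rho)$ and $\psi_j=0$ on $Z_{2j}(\rho)$. The $G'_j$-image of each of these continua contains the $g_j$-image of a fixed disk, so its diameter is bounded below. If the distance between the two images tended to zero along a subsequence, integration over circles which meet both would contradict \eqref{bounded}. This proves (c).
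\end{proof}

\section{Realization of laminations}\label{solution}

\subsection{Continuous solutions}
Let $\So$ be the set of maps $f\in\Sigma$ which are continuous on $\ol\Om$ and constant on classes. With the distance $\sup|f-g|$ it is a complete metric space. The maps for which $f(\Om)$ is dense in the sphere form a $G_\delta$ subset $\So_0$. Its members are admissible and $\e$-tight for all $\e$.

\begin{lem}\label{exist}
An admissible $\e$-tight map lies within $6\e$ of a map from $\So_0$. Every admissible map is a locally uniform limit of maps from $\So_0$. In particular, $\So_0\ne\emptyset$.
\end{lem}

\begin{proof}
Take $\e_0=\e$ and $\e_n>0$ with $5\sum_{n\ge1}\e_n<\e$. Apply Proposition~\ref{step} repeatedly, taking for $\Y$ the open squares of a grid of mesh $\e_n/2$. We get admissible $\e_n$-tight maps, the $n$-th within $5\e_n$ of the next one. Their uniform limit has dense image and a one-point cluster set at each class, so it lies in $\So_0$. For the second claim, first apply Proposition~\ref{step}(a) with $\e=10$ and a small $\delta$. The last claim follows since $f_0$ is admissible.
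\end{proof}

A map from $\So$ may identify different classes. We have two ways of undoing this.

\begin{lem}\label{pair}
If $C_1\ne C_2$ are classes, then the maps with $f(C_1)\ne f(C_2)$ form a dense open subset of $\So_0$.
\end{lem}

\begin{proof}
Only density needs proof. Let $f\in\So_0$ with $f(C_1)=f(C_2)=w$, and let $\e>0$. Proposition~\ref{step} gives an admissible $\e$-tight map $g$ within $5\e$ of $f$ whose continua at $C_1$ and $C_2$ are disjoint. They lie within $6\e$ of $w$. Both miss $g(\Om)$ and meet its closure, so neither separates the other from $\infty$.

Take a grid of mesh $14\e$ in which $w$ is the center of an open square $Y_0$. Enclose the two continua in Jordan domains $Y_1,Y_2$ with disjoint closures contained in $Y_0$. Let $\Y$ consist of $Y_1$, $Y_2$, $Y_0\sm(\ol{Y_1}\cup\ol{Y_2})$ and the other open squares. Each of these sets meets $g(\Om)$ and has diameter less than $20\e$.

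Apply Proposition~\ref{step} to $g$, regarded as a $20\e$-tight map, and then apply Lemma~\ref{exist}. We get a map from $\So_0$ within $105\e+6\delta$ of $f$ whose value at $C_i$ lies within $7\delta$ of $Y_i$. For small $\delta$ these two values differ.
\end{proof}

A \emph{gap} is a component of the closed unit disk with the hulls of all classes removed. Its \emph{base} $B$ is the intersection of its closure with $\T$. As is well known, the gap is the interior of $\ch(B)$, and the ends of each component of $\T\sm B$ are equivalent. A class meets $B$ in at most two points, since its hull misses the gap. It follows that $B$ has no isolated points.

\begin{lem}\label{gap}
Let $f\in\So$ be non-constant on the base $B$ of a gap. Then $f$ is a limit of maps $\tilde f\in\So$ with the following property. If $a\ne b$ are points of $\T$ with $\tilde f(a)=\tilde f(b)$, then $f(a)=f(b)$, and $f$ is constant on $B\cap I$ for one of the components $I$ of $\T\sm\{a,b\}$.
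\end{lem}

\begin{proof}
The set $f(B)$ is a non-degenerate continuous image of a circle. So a Riemann map $R$ of $\Om$ onto the outer complementary domain of $f(B)$, with $R(\infty)=\infty$, is continuous on $\ol\Om$. The map $R^{-1}$ takes connected sets of small diameter to sets of small diameter \cite{Pom}. Hence $g=R^{-1}\circ f$ extends continuously to $\ol\Om$. We have $R\circ g=f$ and $g(B)\subset\T$. Given $a\ne b$ in $\T$, let $\gamma$ be a crosscut of $\Om$ from $a$ to $b$, and let $\Om_1,\Om_2$ be its sides.

Suppose that $a\sim b$ but $g(a)\ne g(b)$. Since $R(g(a))=R(g(b))$, both points lie on $\T$, and $g(\gamma)$ is a crosscut of $\Om$. The chord $\ol{ab}$ misses the gap, so we may assume that $B\subset\ol{\Om_1}$. Then $f(B)$ misses the open side of the Jordan curve $f(\ol\gamma)$ which contains $f(\Om_2)$. The map $R$ sends one component of $\Om\sm g(\gamma)$ into this side. So it sends the adjacent arc of $\T$ into $f(\ol\gamma)\cap f(B)=\{f(a)\}$, which is impossible. Thus $g$ is constant on classes.

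Suppose now that $g(a)=g(b)$. The Jordan curve $g(\ol\gamma)$ has the open unit disk on one side, and we may assume that $g(\Om_2)$ lies on the other. The closure of the latter side meets $\T$ at most in $g(a)$. Hence $g$, and with it $f$, is constant on $B\cap\ol{\Om_2}$.

For $\lambda>1$ let $\tilde f=\lambda^{-1}R(\lambda g)+\mathrm{const}$, with the constant chosen so that $\tilde f\in\Sigma$. This map identifies the same points as $g$, and it tends to $f$ uniformly as $\lambda\to1$.
\end{proof}

\subsection{Solution of the Main Problem}

\begin{thm}\label{main}
A lamination is conformal if and only if it satisfies {\rm (S)} and {\rm (P)}. In that case every admissible map is a locally uniform limit of realizations.
\end{thm}

\begin{proof}
Necessity is Lemma~\ref{nec}. Assume (S) and (P). To each pair of points $x\not\sim y$ we assign a compact neighborhood $N\subset\T\times\T$ of $(x,y)$, missing the diagonal, and one or two \emph{test pairs} of distinct classes. Say that $f$ \emph{separates} $N$ if $f(x')\ne f(y')$ for all $(x',y')\in N$.

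\textbf{Case 1.} The chord $\ol{xy}$ is covered by hulls of classes. Being connected, it meets infinitely many of them. As the test pair take two of these classes which contain neither $x$ nor $y$. Each has points on both sides of $\ol{xy}$. Choose $N$ so that the same is true for all $(x',y')\in N$. Since $\sim_f$ is a lamination, any $f\in\So$ which takes different values on the two classes separates $N$.

\textbf{Case 2.} The chord $\ol{xy}$ meets a gap with base $B$. Then $B$ has infinitely many points on each side of the chord. Choose two inequivalent points of $B$ on each side; their classes form two test pairs. Choose $N$ so that these points keep their sides for all $(x',y')\in N$. If $f\in\So$ distinguishes the classes of each of the two test pairs, then the maps $\tilde f$ of Lemma~\ref{gap} separate $N$.

Countably many of the sets $N$ cover all pairs $x\not\sim y$. Let $\So_1$ consist of the maps in $\So$ which distinguish the classes of each of the corresponding test pairs. It is a $G_\delta$ subset of $\So$, hence a Baire space. By Lemma~\ref{pair}, $\So_0\cap\So_1$ is dense in $\So_0$.

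If $f\in\So_1$, then the maps $\tilde f$ of Lemma~\ref{gap} also lie in $\So_1$. So for each of our countably many sets $N$, the maps which separate $N$ form a dense open subset of $\So_1$. The maps which separate all of them are realizations. Thus realizations are dense in $\So_1$, and Lemma~\ref{exist} completes the proof.
\end{proof}

For $u,v\in W^{1,2}(\Om)$ put $\omega(u,v)=\int_\Om du\wedge dv$. This number depends only on the boundary values. Up to sign it is the usual pairing $\int_\T u\,dv$ of functions of finite norm.

\begin{thm}\label{unique}
A conformal lamination has exactly one realization if and only if $\int_\T u\,dv=0$ for all $u,v\in\D_\sim$. In that case the realization is the map $f_0$ of Section~\ref{refer}.
\end{thm}

\begin{proof}
Suppose that the pairing vanishes on $\D_\sim$. Then $\omega$ vanishes on $V$. If $f,g$ are admissible, then $h=f-g$ is holomorphic with $\re h,\im h\in V$. So $\int_\Om|h'|^2\,dA=\omega(\re h,\im h)=0$, and $f_0$ is the only admissible map.

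Conversely, let the realization be unique. By Theorem~\ref{main} there is only one admissible map. So $f_0$ equals $P_R$ for $R(z)=z$, and by Lemma~\ref{val} the set $K_0$ has zero area. Hence
\[
\omega(\theta_1\circ f_0,\theta_2\circ f_0)=\int_\C d\theta_1\wedge d\theta_2=0
\]
for all Lipschitz functions $\theta_1,\theta_2$ on the sphere. By Theorem~\ref{ref}, $\omega$ vanishes on $V$.
\end{proof}

\begin{rem}
Condition (S) does not follow from (P). Let $K$ be the union of the segments $[0,e^{in}/n]$, $n\ge1$, and let $f$ be a Riemann map of $\Om$ onto its complement. The components of $\T\sm f^{-1}(0)$ correspond to the segments and have disjoint closures. Refine $\sim_f$ by splitting the class $f^{-1}(0)$ into the pairs of ends of these arcs and single points. The new lamination $\sim$ inherits (P).

Let $u$ be the harmonic extension of a function from $\D_\sim$. Then $u\circ f^{-1}$ is continuous in $\C\sm\{0\}$ and has finite energy off $K$. Each circle about $0$ meets $K$ in a finite set. Hence the oscillation of $u\circ f^{-1}$ tends to zero along a sequence of such circles shrinking to $0$. So $u$ takes the same value at the ends of all the arcs, and (S) fails.
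\end{rem}

\subsection{Consequences}
The statements in the next corollary do not mention function spaces, and they require no uniqueness of realizations.

\begin{cor}
The following claims hold.
\begin{enumerate}
\item The intersection of any non-empty family of conformal laminations is conformal.
\item Let $\sim$ be a lamination. Suppose that for each class $C$ there are a neighborhood $U\subset\T$ of $C$ and a conformal lamination $\approx$ such that every $\sim$-class meeting $U$ is an $\approx$-class. Then $\sim$ is conformal.
\end{enumerate}
\end{cor}

\begin{proof}
(1) The intersection $\sim$ is a lamination, and $\D_\sim$ contains $\D_\approx$ for every member $\approx$ of the family. So (S) and (P) hold.

(2) Let $f$ realize $\approx$. If $\theta$ is smooth and supported close to $f(C)$, then $\theta\circ f|_\T$ vanishes outside $U$ and belongs to $\D_\sim$. As in Lemma~\ref{nec}, these functions verify (S) and (P).
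\end{proof}

Finally, let $\lam$ be any family of chords, no two of which cross in the open disk. A lamination is \emph{compatible} with $\lam$ if the ends of each chord of $\lam$ are equivalent. Let $\D_\lam$ consist of the continuous functions with $\|u\|<\infty$ which take equal values at the two ends of each chord of $\lam$.

\begin{cor}
A conformal lamination compatible with $\lam$ exists if and only if {\rm (P)} holds with $\D_\lam$ in place of $\D_\sim$. In that case there is a finest such lamination $\approx$. It is given by $x\approx y$ if and only if $u(x)=u(y)$ for all $u\in\D_\lam$.
\end{cor}

\begin{proof}
If $\sim$ is conformal and compatible with $\lam$, then $\D_\sim\subset\D_\lam$. So (P) holds for $\D_\lam$, and $\approx$ is finer than $\sim$.

Conversely, assume (P) for $\D_\lam$. The relation $\approx$ is closed, identifies the ends of each chord of $\lam$, and has more than one class. Suppose that $a,b,c,d$ are in cyclic order, with $a\approx c$, $b\approx d$ and $a\not\approx b$. Take $u\in\D_\lam$ with $u(a)=2$ and $u(b)=-2$. By Tietze's theorem it extends continuously to the closed disk so as to be constant on each chord of $\lam$. Let $U$ be the component of $\{u>0\}$ in the closed disk which contains $a$.

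On $\T$ the function $(u-1)_+\mathbf 1_U$ is the product of $(u-1)_+$ and a smooth function, so it belongs to $\D_\lam$. Hence $c\in U$. In the same way $b$ and $d$ lie in one component of $\{u<0\}$. This is impossible in a disk. Thus $\approx$ is a lamination. Since $\D_\approx=\D_\lam$, it satisfies (S) and (P), and Theorem~\ref{main} applies.
\end{proof}

\end{document}
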